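\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\B}{\mathbf B}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\ovt}{\mathbin{\overline\otimes}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\PML}{PML}
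\DeclareMathOperator{\Prob}{Prob}

\title[Endomorphisms of $L(\B'_n)$]{Endomorphisms of the von Neumann algebra of the commutator subgroup of the braid group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

We write $\B_n$ for the $n$-string braid group and $\B'_n$ for its commutator subgroup. In answer to a question of Lin, Orevkov \cite{O1} proved that for $n\ge4$ every automorphism of $\B'_n$ extends to a unique automorphism of $\B_n$. We prove that the same rigidity holds for all endomorphisms of the von Neumann algebra of $\B'_n$. Recall that the von Neumann algebra $L(G)$ of a countable group $G$ is generated by the left translations $u_g$ of $\ell^2(G)$.

\begin{theorem}\label{th1}
Let $n\ge4$ and let $\theta:L(\B'_n)\to L(\B'_n)$ be a unital $*$-homomorphism. Then there exist $\alpha\in\Aut(\B_n)$, a character $\chi:\B'_n\to\T$, and a unitary $w\in L(\B'_n)$ such that
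\[
\theta(u_g)=\chi(g)\,w\,u_{\alpha(g)}\,w^*\qquad\text{for all }g\in\B'_n .
\]
In particular, $\theta$ is surjective.
\end{theorem}

Orevkov's theorem is the case in which $\theta$ permutes the unitaries $u_g$ (see \S\ref{s:braid}). His description of $\Out(\B'_n)$ extends as well. Let $\mathbf D_k=\Z_k\rtimes\Z_2$ be the dihedral group.

\begin{corollary}\label{cor1}
Up to unitary conjugacy, the unital endomorphisms of $L(\B'_n)$ form a group. It is isomorphic to $\mathbf D_{n(n-1)}$ for $n\ge5$ and to $\T^2\rtimes\mathbf D_{12}$ for $n=4$.
\end{corollary}

Both statements fail for $n=3$, because the free group $\B'_3$ is isomorphic to a proper subgroup of itself.

Theorem \ref{th1} follows from a result about all mapping class groups. Let $S=S_{g,p}$ be a connected oriented surface of genus $g$ with $p$ punctures. We denote its \emph{complexity} $3g-3+p$ by $\xi(S)$, its extended mapping class group by $\Mod^\pm(S)$, and its curve graph by $C(S)$.

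Let $G_1,G_2$ be countable groups and let $Q$ be a von Neumann algebra with separable predual and a faithful normal tracial state. A \emph{$Q$-embedding of $G_1$ into $G_2$} (compare \cite{DV}) is a nonzero separable Hilbert space $H$ with mutually commuting representations of $G_1$, $G_2$, and $Q$ such that:
\begin{itemize}
\item for $i=1,2$, the actions of $G_i$ and $Q$ extend to a normal unital representation of $L(G_i)\ovt Q$;
\item $H$ has finite dimension over $L(G_2)\ovt Q$.
\end{itemize}
For example, a normal unital homomorphism $\theta:L(G_1)\to L(G_2)$ gives the $\C$-embedding $H=\ell^2(G_2)$ with $(g,h)v=\theta(u_g)vu_h^*$.

\begin{theorem}\label{th2}
Let $\xi(S_1)\ge2$ and $\xi(S_1)\ge\xi(S_2)\ge1$. Let $G_i$ be a finite index subgroup of $\Mod^\pm(S_i)$, and let $\cI$ be the set of graph isomorphisms $C(S_1)\to C(S_2)$. Then every $Q$-embedding $H$ of $G_1$ into $G_2$ is an orthogonal sum of $Q$-submodules of finite $Q$-dimension,
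\[
H=\bigoplus_{\varphi\in\cI}H_\varphi,\qquad\text{where}\quad (g,h)H_\varphi=H_{h\varphi g^{-1}}\quad\text{for }(g,h)\in G_1\times G_2 .
\]
In particular, $\xi(S_1)=\xi(S_2)$, and $H$ also has finite dimension over $L(G_1)\ovt Q$.
\end{theorem}

The group $\B'_3$ shows that the condition $\xi(S_1)\ge2$ is needed, and the inclusion $\B'_n\subset\B'_{n+1}$ shows that $\xi(S_1)\ge\xi(S_2)$ is needed.

\begin{corollary}\label{cor2}
{\rm(a)} If $n\ge4$ and $L(\B'_n)$ embeds unitally into its amplification $L(\B'_n)^t$, then $t$ is an integer and the image has Jones index $t^2$.

{\rm(b)} For $n,m\ge3$, the algebra $L(\B'_n)$ embeds into $L(\B'_m)$ if and only if $n\le m$. The same holds for $L(\B_n)$ and $L(\B_m)$.
\end{corollary}

The endomorphisms of the group $\B'_n$ were classified by Kordek and Margalit \cite{KM} for $n\ge7$ and by Orevkov \cite{O2} for the remaining $n$; see \cite{DHMS} for recent results on homomorphisms between braid groups. Kida \cite{K2} proved that mapping class groups are rigid for measure equivalence. Two recent papers are the closest to this one. Gurieva \cite{Gu} obtains a one-sided version of Kida's theorem, for measurable self-embeddings. The preprint \cite{W} proves that mapping class groups of closed surfaces, and the central quotients of $\B_n$ for $n\ge5$, are $W^*$-superrigid. Superrigidity concerns isomorphisms of von Neumann algebras, and we claim no novelty for the case where $\theta$ is assumed to be bijective. The point of Theorems \ref{th1} and \ref{th2} is that neither surjectivity nor finite index is assumed. Other factors whose self-embeddings can all be described were constructed by Popa and Vaes \cite{PV}.

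As in \cite{K2,Gu}, the proof produces a map between curve graphs. In our setting the image of a curve is a projection-valued measure on $C(S_2)$ (\S\S\ref{s:fix}--\ref{s:twist}), and one has to prove that the measures attached to intersecting curves commute (\S\ref{s:proof}).

\section{Preliminaries}

\subsection{Curves and pure subgroups}
We refer to \cite{FM} for basic facts on surfaces. A \emph{curve} is an isotopy class of essential non-peripheral simple closed curves. Two curves are \emph{adjacent} in $C(S)$ if they are distinct and disjoint. We also write $C(S)$ for the set of curves. A \emph{multicurve} is a possibly empty set $\sigma$ of pairwise adjacent curves. Its \emph{pieces} are the components $W$ of $S\setminus\sigma$, regarded as punctured surfaces, so that $C(W)\subset C(S)$ and
\begin{equation}\label{e:xi}
|\sigma|+\sum_W\xi(W)=\xi(S).
\end{equation}
A piece is \emph{large} if it is not a pair of pants. For a set $F$ of curves or of measured laminations, $F^\perp$ is the set of curves which have zero intersection number with every element of $F$. Thus $\sigma^\perp$ consists of $\sigma$ and the curves of its pieces.

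We call a finite index subgroup $\Gamma\subset\Mod^\pm(S)$ \emph{pure} if it preserves the orientation, fixes every puncture, and acts trivially on $H_1(S;\Z_3)$. Let $\Gamma_F$ be the pointwise stabilizer of a set of curves $F$. By \cite[Chapter 1]{I1}, $\Gamma$ is torsion-free, and an element of $\Gamma$ which preserves a multicurve $\sigma$ fixes each of its curves and each of its pieces. Moreover, the restriction homomorphisms $\rho_W:\Gamma_\sigma\to\Mod(W)$ have torsion-free images. Hence $\ker\rho_W=\Gamma_{\sigma\cup C(W)}$. The group
\[
D_\sigma=\bigcap_W\ker\rho_W=\Gamma_{\sigma^\perp}
\]
consists of the multitwists about $\sigma$ which lie in $\Gamma$. It is central in $\Gamma_\sigma$. If two curves $c$ and $c'$ intersect, then suitable elements of $D_c$ and $D_{c'}$ generate a free group of rank two.

We say that a set of curves $F$ is \emph{closed} if it contains every curve fixed by $\Gamma_F$.

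\begin{lemma}\label{l:curves}
{\rm(a)} Every set of curves $F$ has a finite subset $F_0$ with $\Gamma_{F_0}=\Gamma_F$. In particular, there are only countably many closed sets.

{\rm(b)} If $F$ is closed and a subset of $F$ fills a large piece $W$ of some multicurve, then $F$ contains $C(W)$ and the curves which bound $W$.

{\rm(c)} For a curve $d$, a closed set containing $d^\perp$ equals $d^\perp$ or $C(S)$.

{\rm(d)} If $F$ is a nonempty set of curves or of measured laminations and $F^\perp\ne\varnothing$, then $\partial F:=F^\perp\cap F^{\perp\perp}$ is a nonempty multicurve.
\end{lemma}

\begin{proof}
A set of curves $F$ fills an essential subsurface $R$, which may be disconnected and may have annular components. Increasing chains of such subsurfaces have bounded length, so a finite subset $F_0$ already fills $R$. An element of $\Gamma_{F_0}$ preserves each component of $R$. On each non-annular component it has finite order, hence is trivial. So it fixes every curve which can be isotoped into $R$. This proves (a) and (b).

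Part (c) holds because no nontrivial element of $D_d$ fixes a curve outside $d^\perp$. For (d), let $R$ be the subsurface filled by $F^\perp$. Every element of $F$ can be moved off $R$. Hence $R$ is a proper subsurface, and its essential boundary curves belong to $\partial F$. The curves of $\partial F$ are pairwise disjoint by definition.
\end{proof}

\subsection{Tilings}
Put $r(S)=\lfloor(\xi(S)+1)/2\rfloor$. A multicurve with $k$ large pieces has at least $k-1$ curves, so $k\le r(S)$ by \eqref{e:xi}. A \emph{tiling} is a multicurve with exactly $r(S)$ large pieces, all of complexity one. These pieces are its \emph{tiles}. A tiling has $\xi(S)-r(S)$ curves.

\begin{lemma}\label{l:tiling}
Every curve belongs to a tiling or lies in a tile of a tiling.
\end{lemma}

\begin{proof}
If $\xi(S)\ge2$, cut off a one-holed torus when the genus is positive, and a disk with three punctures otherwise. The rest has complexity $\xi(S)-2$. Repeating this gives a tiling. If $\xi(S)$ is even, the last piece is a pair of pants, and we can arrange that it contains any given puncture.

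All nonseparating curves are equivalent, so each of them lies in a tile which is a one-holed torus. Let $c$ separate $S$ into $S'$ and $S''$, and tile both sides. If $\xi(S')$ or $\xi(S'')$ is odd, then $r(S')+r(S'')=r(S)$, and the two tilings together with $c$ form a tiling of $S$. Otherwise $r(S')+r(S'')=r(S)-1$. In this case choose both pairs of pants adjacent to $c$. Their union is one more tile, and it contains $c$.
\end{proof}

\subsection{Observables}
An \emph{observable} on a Hilbert space, with values in a countable set $I$, is a family $(E_x)_{x\in I}$ of mutually orthogonal projections with sum $1$. Observables \emph{commute} if their projections do. A \emph{joint value} of finitely many commuting observables is a tuple of values for which the product of the corresponding projections is nonzero.

We treat commuting observables as discrete random variables. An assertion about them means that the assertion holds for every joint value. The \emph{projection of an event} is the sum of the above products over the tuples in the event. If an assertion involves only some members of a commuting family, its validity does not depend on the other members. So it can be proved in one commuting family and used in another.

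\section{Curves fixed by a subgroup}\label{s:fix}

In \S\S\ref{s:fix}--\ref{s:twist} we keep the hypotheses of Theorem \ref{th2}. Let $\Gamma\subset G_1$ and $\Lambda\subset G_2$ be the largest pure subgroups. They are normal, and $H$ is a $Q$-embedding of $\Gamma$ into $\Lambda$. The letters $A,B$ denote subgroups of $\Gamma$, and $K$ denotes a subgroup of $\Lambda$. A group element and the operator by which it acts are denoted by the same letter.

\subsection{The projections $p(A,K)$}
For any countable group $G$, a normal $L(G)\ovt Q$-module embeds into $\ell^2(G)\otimes V$ for some $Q$-module $V$. Compressing the multiplication operators gives a normal unital positive map
\begin{equation}\label{e:Psi}
\Psi:\ell^\infty(G)\to Q',\qquad g\Psi(f)g^{-1}=\Psi(g\cdot f),
\end{equation}
where $Q'$ is the commutant of $Q$ on the module and $(g\cdot f)(x)=f(g^{-1}x)$.

Let $M_K$ be the algebra of operators on $H$ which commute with $K$ and $Q$. It has a faithful normal semifinite trace $\Tr_K$ which measures dimension over $L(K)\ovt Q$. Let $\cS(A,K)$ be the set of positive $T\in M_K$ which commute with $A$ and for which the sum $\sum_{g\in\Lambda/K}gTg^{-1}$ is bounded. For such $T$,
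\[
\Tr_K(T)=\Tr_\Lambda\Bigl(\sum_{g\in\Lambda/K}gTg^{-1}\Bigr)<\infty .
\]
Hence $\omega_T(x)=\Tr_K(T^{1/2}xT^{1/2})$ is a bounded normal positive functional on $M_K$. It is invariant under conjugation by $A$. If $x\ge0$ and $\omega_T(x)=0$, then $xT=0$.

Let $p(A,K)$ be the projection onto the closed span of the ranges of all $T\in\cS(A,K)$. This is a form of Popa's intertwining by bimodules \cite{P}. Conjugation by $(g,h)\in G_1\times G_2$ takes $p(A,K)$ to $p(gAg^{-1},hKh^{-1})$.

\begin{lemma}\label{l:p}
{\rm(a)} $p(A,K)$ is decreasing in $A$ and increasing in $K$, and $p(A,\Lambda)=1$.

{\rm(b)} If $T\in\cS(A,K)$ and $T_1\in\cS(A,K_1)$, then $T_1TT_1\in\cS(A,K\cap K_1)$, and $T_1$ commutes with $p(A,K)$. Moreover, $p(A,K)p(A,K_1)=p(A,K\cap K_1)$.

{\rm(c)} If $A$ is infinite, then $p(A,1)=0$.

{\rm(d)} If $K$ is abelian and $a,b\in\Gamma$ generate a free group of rank two, then $p(\langle a\rangle,K)\,p(\langle b\rangle,K)=0$.
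\end{lemma}

\begin{proof}
(a) If $K\subset K_1$ and $T\in\cS(A,K)$, then $T\le\sum_{g\in K_1/K}gTg^{-1}\in\cS(A,K_1)$. The other claims are clear.

(b) Since $K_1/(K\cap K_1)$ injects into $\Lambda/K$, the sum of the conjugates of $T_1TT_1$ over $K_1/(K\cap K_1)$ is at most a multiple of $T_1$. This gives the first claim. It follows that $T_1$ maps the range of $p(A,K)$ into the range of $p(A,K\cap K_1)\le p(A,K)$. Being self-adjoint, $T_1$ commutes with $p(A,K)$. Letting $T_1$ vary, we see that $p(A,K_1)$ commutes with $p(A,K)$ and that their product is at most $p(A,K\cap K_1)$. The opposite inequality follows from (a).

(c) Let $T\in\cS(A,1)$ and take \eqref{e:Psi} for $G=A$. Then $\omega_T\Psi$ is a finite invariant measure on $A$. Hence it vanishes, and $T=0$.

(d) Take \eqref{e:Psi} for $G=\langle a,b\rangle$ and average its $K$-conjugates with an invariant mean. We get a $G$-equivariant unital positive map $\bar\Psi:\ell^\infty(G)\to M_K$. Let $U$ be the set of reduced words which begin with $a^{\pm1}$, and put $x=\bar\Psi(1_U)$. Let $T\in\cS(\langle a\rangle,K)$ and $T_1\in\cS(\langle b\rangle,K)$. The sets $a^j(G\setminus U)$ are pairwise disjoint, so $\omega_T(1-x)=0$ and $xT=T$. The sets $b^jU$ are pairwise disjoint, so $xT_1=0$. Therefore $T_1T=T_1xT=0$.
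\end{proof}

\subsection{The observable $\Fix(A)$}
By Lemma \ref{l:p}(b), the projections $p(A,\Lambda_d)$, $d\in C(S_2)$, commute. So they have a joint spectral measure on the space of subsets of $C(S_2)$. If $F_0$ is finite and $\Lambda_{F_0}$ fixes a curve $d'$, then
\[
\prod_{d\in F_0}p(A,\Lambda_d)=p(A,\Lambda_{F_0})\le p(A,\Lambda_{d'}).
\]
By Lemma \ref{l:curves}(a), the spectral measure is therefore carried by the countable family of closed sets. It is thus an observable $(E^A_F)_F$, which we denote by $\Fix(A)$. For any set of curves $F$,
\begin{equation}\label{e:event}
p(A,\Lambda_F)\ \text{ is the projection of the event }\ F\subset\Fix(A).
\end{equation}
Conjugation by $(g,h)\in G_1\times G_2$ takes $E^A_F$ to $E^{gAg^{-1}}_{hF}$. By Lemma \ref{l:p}(c),
\begin{equation}\label{e:notall}
\Fix(A)\ne C(S_2)\qquad\text{if $A$ is infinite.}
\end{equation}

\begin{lemma}\label{l:fix}
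Suppose that $B$ normalizes $A$. Then $\Fix(A)$ and $\Fix(B)$ commute, and the following holds.

{\rm(a)} If $B\subset A$, then $\Fix(A)\subset\Fix(B)$.

{\rm(b)} Let $\sigma\subset\Fix(B)$ be a multicurve. If a curve $d$ is fixed by all elements of $\Lambda_\sigma$ which preserve $\Fix(A)$, then $d\in\Fix(B)$.

{\rm(c)} Let $W$ be a large piece of a multicurve $\sigma\subset\Fix(B)$ such that $C(W)\cap\Fix(B)=\varnothing$. Then $\Fix(A)$ contains either all curves of $W$ or none of them.
\end{lemma}

\begin{proof}
Let $F$ be a closed set and let $K$ be its setwise stabilizer in $\Lambda$. The projection $E^A_F$ commutes with $B$, $K$, and $Q$, and its conjugates over $\Lambda/K$ are mutually orthogonal. So $E^A_F\in\cS(B,K)$, and the observables commute by Lemma \ref{l:p}(b). Part (a) follows from Lemma \ref{l:p}(a). Part (b) follows from
\[
E^A_F\,p(B,\Lambda_\sigma)\le p(B,K)\,p(B,\Lambda_\sigma)=p(B,K\cap\Lambda_\sigma).
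\]
For (c), suppose that $F_W=\Fix(A)\cap C(W)$ is nonempty. If it does not fill $W$, then Lemma \ref{l:curves}(d), applied in $W$, gives a nonempty multicurve $\partial F_W\subset C(W)$. This multicurve lies in $\Fix(B)$ by (b), contrary to the hypothesis. So $F_W$ fills $W$, and Lemma \ref{l:curves}(b) applies.
\end{proof}

In particular, $\Fix(A)$ and $\Fix(B)$ commute when $A$ and $B$ are nested or commute elementwise. The next lemma says that a non-central twist cannot become central.

\begin{lemma}\label{l:central}
Let $c,c'$ be intersecting curves on $S_1$, and let $B$ contain $D_c$ and $D_{c'}$. Then no multicurve $\sigma$ satisfies both $\sigma\subset\Fix(B)$ and $\sigma^\perp\subset\Fix(D_c)$.
\end{lemma}

\begin{proof}
Let $1\ne t\in D_{c'}$. The curves $t^jc$, $j\in\Z$, intersect pairwise. So the projections $p_j=p(D_{t^jc},D_\sigma)=t^jp_0t^{-j}$ are mutually orthogonal by Lemma \ref{l:p}(a,d). They lie in $M_{\Lambda_\sigma}$ because $\Lambda_\sigma$ normalizes $D_\sigma$. For $T\in\cS(B,\Lambda_\sigma)$, the numbers $\omega_T(p_j)$ are equal and have a finite sum. Hence $p_0T=0$. Thus $p(D_c,D_\sigma)\,p(B,\Lambda_\sigma)=0$, which is the assertion by \eqref{e:event}.
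\end{proof}

\section{Commuting subgroups}\label{s:comm}

This section proves the following statement.

\begin{proposition}\label{p:comm}
Let $A,B\subset\Gamma$ commute elementwise, and let $B$ be non-amenable. Then every multicurve $\sigma$ which is maximal among those contained in $\Fix(AB)$ has a large piece $W$ such that
\[
C(W)\subset\Fix(A)\qquad\text{and}\qquad C(W)\cap\Fix(B)=\varnothing .
\]
\end{proposition}

The proof combines Kida's use of boundaries \cite{K1} with Ozawa's solidity argument \cite{Oz}. The passage from continuous to Borel functions is in the spirit of \cite{BIP}.

We need one deep fact. Let $\xi(W)\ge1$ and let $\EL(W)$ be the space of supports of the measured laminations $\lambda$ on $W$ with $\lambda^\perp=\varnothing$. It is the Gromov boundary of the curve graph \cite{Kl}, or of the Farey graph if $\xi(W)=1$. Kida \cite[Theorem 1.4]{K1} proved that it is a standard Borel space on which $\Mod(W)$ acts amenably with respect to every quasi-invariant probability measure. Every probability measure $\nu$ is absolutely continuous with respect to a quasi-invariant one. So, by the Reiter characterization of amenability \cite{AR}, there are Borel maps $\mu_k:\EL(W)\to\Prob(\Mod(W))$ such that
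\begin{equation}\label{e:reiter}
\lim_{k\to\infty}\int\|g\mu_k(y)-\mu_k(gy)\|_1\,d\nu(y)=0\qquad\text{for every }g .
\end{equation}

\subsection{A reduction}
Suppose that the proposition fails for some joint value of $\Fix(A)$, $\Fix(B)$, $\Fix(AB)$ and some $\sigma$. By maximality, $\Fix(AB)$ contains no curve of any piece of $\sigma$. By Lemma \ref{l:fix}(c), there is then a set $\cW$ of large pieces such that the following event has a nonzero projection $z$:
\begin{itemize}
\item $\sigma\subset\Fix(AB)$;
\item $C(W)\cap\Fix(B)=\varnothing$ and $C(W)\not\subset\Fix(A)$ for $W\in\cW$;
\item $C(W)\subset\Fix(B)$ for all other pieces $W$.
\end{itemize}
Put $G=\Lambda_\sigma$, $N_W=\ker\rho_W\subset G$, and $K=G\cap\bigcap_{W\notin\cW}N_W$. The projection $z$ commutes with $AB$, $G$, and $Q$. Since $z\le p(AB,G)$, there is $T\in\cS(AB,G)$ with $zT\ne0$. It commutes with $z$ by Lemma \ref{l:p}(b). Let $e\ne0$ be the spectral projection of $zT$ for an interval $[\delta,\infty)$ with $\delta>0$. Then $e\in\cS(AB,G)$ and $e\le z$. By \eqref{e:event},
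\begin{equation}\label{e:hyp}
e\,p(A,N_W)=0,\qquad e\,p(B,\Lambda_d)=0,\qquad e\le p(B,K)
\end{equation}
for all $W\in\cW$ and $d\in C(W)$. We shall deduce that $B$ is amenable. Operators on $eH$ are extended by zero when necessary.

\subsection{A measure at infinity}
Embed $H$ into $\ell^2(G)\otimes V$ as a module over $G$ and $Q$. Let $\mathcal F$ be the closed convex hull, for pointwise weak convergence, of the maps
\[
\ell^\infty(G)\to\mathcal B(eH),\qquad f\mapsto a^{-1}efea\qquad(a\in A).
\]
It is compact and consists of $G$-equivariant unital positive maps whose values commute with $Q$.

\begin{lemma}\label{l:escape}
There is $\Phi\in\mathcal F$ such that $\Phi(1_{gN_W})=0$ for all $g\in G$ and $W\in\cW$.
\end{lemma}

\begin{proof}
Let $\Phi\in\mathcal F$ and $W\in\cW$. Every $T$ in the weakly closed convex hull of the $A$-conjugates of $\Phi(1_{N_W})$ lies in $M_{N_W}$ and satisfies $\sum_{g\in G/N_W}gTg^{-1}\le e$. So this hull is bounded in $L^2(M_{N_W},\Tr_{N_W})$. Its unique element of least $L^2$-norm commutes with $A$. That element belongs to $\cS(A,N_W)$, and it is zero by \eqref{e:hyp}. By compactness, some map in the closed convex hull of the $A$-conjugates of $\Phi$ vanishes on $1_{N_W}$. We repeat this for each $W\in\cW$, which preserves the vanishing already obtained, and then use equivariance.
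\end{proof}

Fix such a $\Phi$. For $s\in G$ write $f^s(g)=f(gs)$. Call $v\in eH$ \emph{bounded} if $\|xv\|^2\le C\Tr_G(x^*x)$ for some $C$ and all $x\in eM_Ge$. Since $\Tr_G(e)<\infty$, the bounded vectors are dense.

\begin{lemma}\label{l:estimate}
Let $b\in B$, let $v,w\in eH$ be bounded unit vectors, and let $\varepsilon>0$. Then there are a finite set $J\subset G$ and a constant $C_1$ such that, for all real $f\in\ell^\infty(G)$,
\begin{equation}\label{e:est}
\bigl|\langle(\Phi(f)b-b\Phi(f))v,w\rangle\bigr|\le2\varepsilon\|f\|_\infty+C_1\sum_{s\in J}\bigl\langle\Phi\bigl((f-f^s)^2\bigr)w,w\bigr\rangle^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $M$ be the commutant of $G$ and $Q$ on $\ell^2(G)\otimes V$, and regard $b$ as an element of $eMe=eM_Ge$. For $x\in M$ and $a\in A$, the trace property gives $\|xav\|^2\le C\Tr_G(ex^*xe)$, and similarly for $w$. Let $R_s$ be the right translation with $R_sfR_s^{-1}=f^s$. The finite sums $b_0=\sum_{s\in J}R_s\otimes b_s$, with $b_s$ commuting with $Q$, are $\sigma$-strong$^*$ dense in $M$. So we can choose $b_0$ with
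\[
\|(b-b_0)av\|\le\varepsilon,\qquad\|(b-b_0)^*aw\|\le\varepsilon\qquad\text{for all }a\in A .
\]
Since $fb_0-b_0f=\sum_s(f-f^s)(R_s\otimes b_s)$, we get
\[
|\langle(fb-bf)av,aw\rangle|\le2\varepsilon\|f\|_\infty+\sum_{s\in J}\|b_s\|\,\|(f-f^s)aw\| .
\]
As $a$ commutes with $b$, this is \eqref{e:est} for the map $f\mapsto a^{-1}efea$, with $C_1=\max\|b_s\|$. The inequality passes to convex combinations, by concavity of the square root, and to limits.
\end{proof}

\begin{lemma}\label{l:boundary}
There is a $G$-equivariant positive operator-valued measure on $Y=\prod_{W\in\cW}\EL(W)$, of total mass $e$, whose values commute with $B$ and $Q$.
\end{lemma}

\begin{proof}
For $W\in\cW$, choose a point $o_W$ in the Teichm\"uller space $\mathcal T(W)$, and let $\overline{\mathcal T}(W)=\mathcal T(W)\cup\PML(W)$ be Thurston's compactification. Let $X$ be the closure of the image of
\[
\iota:G\to\prod_{W\in\cW}\overline{\mathcal T}(W)^G,\qquad\iota(g)=\bigl(\rho_W(gs)o_W\bigr)_{W,s}.
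\]
It is compact and metrizable, and the left and right translations of $G$ extend to it. The map $f\mapsto\Phi(f\circ\iota)$ on continuous functions defines an equivariant positive operator-valued measure on $X$, which we also denote by $\Phi$. Inequality \eqref{e:est} extends to bounded real Borel functions on $X$. Indeed, such a function $f$ is a limit of continuous functions bounded by $\|f\|_\infty$, almost everywhere for $\Phi$ and its right translates.

The set $\{x\in X\mid x_{W,1}\in\mathcal T(W)\}$ is the union of the open and closed sets $\{x_{W,1}=\rho_W(g)o_W\}$, whose preimages in $G$ are the cosets $gN_W$. By Lemma \ref{l:escape}, $\Phi$ is carried by the set $X_\infty$ of limits of sequences $\iota(g_k)$ with $\rho_W(g_k)\to\infty$ for all $W\in\cW$.

Let $x\in X_\infty$, and let $\lambda,\lambda'$ be measured laminations representing $x_{W,1}$ and $x_{W,s}$. The hyperbolic lengths of any curve at $\rho_W(g)o_W$ and at $\rho_W(gs)o_W$ agree up to a bounded factor depending only on $s$. Hence the functions $i(\lambda,\cdot)$ and $i(\lambda',\cdot)$ agree up to a bounded factor on curves, and by continuity on all measured laminations. So $\lambda^\perp=\lambda'^\perp$ and $i(\lambda,\lambda')=0$. Define $\psi_W(x)$ to be the multicurve $\partial\{\lambda\}\subset C(W)$ if $\lambda^\perp\ne\varnothing$, and the support of $\lambda$ otherwise. In either case $\lambda'$ gives the same result. Thus the Borel map $\psi=(\psi_W)_{W\in\cW}$ on $X_\infty$ is equivariant for left translations and invariant under right translations.

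For Borel functions which factor through $\psi$, the sum in \eqref{e:est} vanishes. Since $\varepsilon$ is arbitrary, the measure $\psi_*\Phi$ commutes with $B$. Finally, for a nonempty multicurve $\beta\subset C(W)$, the operator $\Phi(\{\psi_W=\beta\})$ lies in $\cS(B,\Lambda_{\sigma\cup\beta})$ and is at most $e$. It is zero by \eqref{e:hyp}. So $\psi_*\Phi$ is carried by $Y$.
\end{proof}

\subsection{An invariant mean on $B$}
Let $\pi$ be the minimal Naimark dilation of the measure of Lemma \ref{l:boundary}. It is a projection-valued measure on $Y$, acting on a space $\tilde H\supset eH$ spanned by the vectors $\pi(f)v$, $v\in eH$. The formulas
\[
x\,\pi(f)v=\pi(f)xv\quad(x\in L(B)\ovt Q),\qquad g\,\pi(f)v=\pi(g\cdot f)gv\quad(g\in K)
\]
define a normal representation of $L(B)\ovt Q$ and a unitary representation of $K$ which commute. Take the map \eqref{e:Psi} for the group $B$ and the module $\tilde H$, and average it over the abelian group $D_\sigma\subset K$. We get a $B$-equivariant unital positive map $\bar\Psi:\ell^\infty(B)\to\mathcal B(\tilde H)$ whose values commute with $D_\sigma$ and $Q$.

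The group $\bar K=K/D_\sigma$ embeds into $\prod_{W\in\cW}\Mod(W)$. Let $\nu$ be a probability measure on $Y$ with the same null sets as $\pi$. Take the maps \eqref{e:reiter} for the marginals of $\nu$, form their products, and push these forward by a $\bar K$-equivariant map $\prod\Mod(W)\to\bar K$. This gives Borel maps $\mu_k:Y\to\Prob(\bar K)$ which satisfy \eqref{e:reiter} for all $g\in K$. Define isometries
\[
V_k:eH\to\ell^2(\bar K,\tilde H),\qquad(V_kv)(h)=\pi\bigl(\mu_k(\cdot)(h)^{1/2}\bigr)v .
\]
They intertwine the actions of $B$ and $Q$. Let $K$ act on $\ell^2(\bar K,\tilde H)$ by $(g\eta)(h)=g\eta(g^{-1}h)$. Then
\[
\|gV_kv-V_kgv\|^2\le\int\|g\mu_k(y)-\mu_k(gy)\|_1\,d\langle\pi(y)v,v\rangle\longrightarrow0 .
\]
For $f\in\ell^\infty(B)$, the operator $\hat f=\bigoplus_{h\in\bar K}h\bar\Psi(f)h^{-1}$ commutes with $K$ and $Q$. So the weak limit $\Theta(f)$ of $V_k^*\hat fV_k$ along a free ultrafilter lies in $eM_Ke$. The map $\Theta$ is positive and $B$-equivariant, and $\Theta(1)=e$.

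By \eqref{e:hyp} and Lemma \ref{l:p}(b), there is a nonzero $T=eTe\in\cS(B,K)$. Then $\omega_T\Theta$ is a nonzero invariant positive functional on $\ell^\infty(B)$. So $B$ is amenable, and this contradiction proves Proposition \ref{p:comm}. \qed

\section{Dehn twists}\label{s:twist}

We now count commuting non-amenable subgroups, as Kida does in \cite[Theorem 1.2]{K1}. Let $r=r(S_1)$ and let $\tau$ be a tiling of $S_1$ with tiles $U_1,\dots,U_r$. It is nonempty because $\xi(S_1)\ge2$. Put $A_0=D_\tau$, and for $1\le i\le r$ let $A_i$ be generated by the groups $D_c$, $c\in C(U_i)$. The groups $A_0,\dots,A_r$ commute with each other, and $A_1,\dots,A_r$ are non-amenable. Let $A=A_0A_1\cdots A_r$.

\begin{lemma}\label{l:rank}
The set $\sigma=\Fix(A)$ is a multicurve with exactly $r=r(S_2)$ large pieces. They can be numbered $W_1,\dots,W_r$ so that $C(W_i)\cap\Fix(A_i)=\varnothing$ and $C(W_i)\subset\Fix(D_\tau)$.
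\end{lemma}

\begin{proof}
Let $\sigma$ be any maximal multicurve in $\Fix(A)$. For each $i\ge1$, apply Proposition \ref{p:comm} to $\prod_{j\ne i}A_j$ and $A_i$. All the groups involved are normal in $A$, so their observables commute. We obtain large pieces $W_i$ with $C(W_i)\cap\Fix(A_i)=\varnothing$ and $C(W_i)\subset\Fix(A_j)$ for $j\ne i$. These pieces are therefore distinct. Since $r(S_2)\le r$, we have $r(S_2)=r$, and there are no other large pieces.

Suppose that two curves of $\Fix(A)$ intersect, and let $R$ be the subsurface which they fill. By Lemma \ref{l:curves}(b), we can choose $\sigma$ to contain the boundary curves of $R$ and a pants decomposition of $R$. Then $\sigma\setminus C(R)$ has $r+1$ large pieces, which is impossible. So $\Fix(A)=\sigma$.
\end{proof}

\begin{lemma}\label{l:chain}
We have $\xi(S_1)=\xi(S_2)$, the multicurve $\sigma$ is a tiling, and there is a bijection $c\mapsto d(c)$ from $\tau$ to $\sigma$ such that $\Fix(D_c)=d(c)^\perp$. Moreover, for each single $c\in\tau$ we have $\Fix(\Gamma_c)=\{d(c)\}$.
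\end{lemma}

\begin{proof}
Given $c\in\tau$, choose a chain $\varnothing=\tau_0\subset\tau_1\subset\dots\subset\tau_m=\tau$ with $|\tau_j|=j$ and $\tau_1=\{c\}$. Here $m=\xi(S_1)-r$. The groups $\Gamma_{\tau_j}$ are nested and contain $A$, and the subgroups of $D_\tau$ are central in $A$. So their observables commute with each other and with those of Lemma \ref{l:rank}. Put $\sigma_j=\Fix(\Gamma_{\tau_j})$. Then $\sigma_0\subset\dots\subset\sigma_m\subset\sigma$. We claim that
\begin{equation}\label{e:twist}
\sigma_j^\perp\subset\Fix(D_{\tau_j}).
\end{equation}
Indeed, let $W$ be a large piece of $\sigma_j$. It contains some $W_i$, since otherwise $\sigma\setminus C(W)$ would have $r+1$ large pieces. Hence $\Fix(D_{\tau_j})\supset\Fix(D_\tau)$ contains a curve of $W$. By Lemma \ref{l:fix}(c) it contains all of them, and by Lemma \ref{l:fix}(a) it contains $\sigma_j$. This proves \eqref{e:twist}.

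Let $c_j$ be the curve in $\tau_j\setminus\tau_{j-1}$. It intersects some curve disjoint from $\tau_{j-1}$. If $\sigma_j=\sigma_{j-1}$, then $\sigma_j\subset\Fix(\Gamma_{\tau_{j-1}})$ and $\sigma_j^\perp\subset\Fix(D_{c_j})$, contrary to Lemma \ref{l:central}. So the chain $(\sigma_j)$ is strictly increasing. On the other hand, $|\sigma|\le\xi(S_2)-r\le m$ by \eqref{e:xi}. Hence $\xi(S_2)=\xi(S_1)$, the multicurve $\sigma$ is a tiling, and $|\sigma_j|=j$.

Write $\sigma_1=\{d(c)\}$. Then $\Fix(D_c)=d(c)^\perp$ by \eqref{e:twist}, \eqref{e:notall}, and Lemma \ref{l:curves}(c). If $c'\in\tau$ is different from $c$, then $d(c')\ne d(c)$ by Lemma \ref{l:central}, applied to $D_{c'}\subset\Gamma_c$. Since $|\sigma|=|\tau|$, the map $c\mapsto d(c)$ is a bijection.
\end{proof}

\begin{proposition}\label{p:X}
For every curve $c$ on $S_1$ there is an observable $X_c$ with values in $C(S_2)$ such that
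\[
\Fix(\Gamma_c)=\{X_c\}\qquad\text{and}\qquad\Fix(D_c)=X_c^\perp .
\]
If $c$ and $c'$ are adjacent, then $X_c$ and $X_{c'}$ commute and take adjacent values.
\end{proposition}

\begin{proof}
For the first assertion, Lemmas \ref{l:tiling} and \ref{l:chain} allow us to assume that $c$ lies in the tile $U_1$ of a tiling $\tau$. The groups $D_c$, $D_{c'}$ ($c'\in\tau$), and $A_2,\dots,A_r$ commute with each other and lie in $B=\Gamma_c$. So all their observables commute with each other and with $\Fix(B)$. By Lemmas \ref{l:rank} and \ref{l:chain}, the curves $d(c')$ form a tiling $\sigma$, whose tiles can be numbered so that $\Fix(A_i)$ contains no curve of $W_i$ for $i\ge2$. Lemma \ref{l:fix}(a) gives $\Fix(B)\subset\sigma\cup C(W_1)$. Lemma \ref{l:central}, applied to $D_{c'}\subset B$, gives $d(c')\notin\Fix(B)$. Thus $\Fix(B)\subset C(W_1)$.

The group $B$ is non-amenable and $D_c$ is central in it. If $\Fix(B)$ were empty, Proposition \ref{p:comm} would give $\Fix(D_c)=C(S_2)$, contrary to \eqref{e:notall}. If $\Fix(B)$ contained two curves, they would fill $W_1$, and $\Fix(B)$ would meet $\sigma$ by Lemma \ref{l:curves}(b). So $\Fix(B)$ is a single curve $d$ of $W_1$.

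Let $W$ be a large piece of $\{d\}$. Since $d$ cuts $W_1$ into pairs of pants, $C(W)$ contains some $d(c')$. Any mapping class which preserves $d(c')^\perp$ fixes $d(c')$. As $D_c$ normalizes $D_{c'}$, Lemma \ref{l:fix}(b), with the empty multicurve, gives $d(c')\in\Fix(D_c)$. Now Lemma \ref{l:fix}(c) gives $C(W)\subset\Fix(D_c)$. Also $d\in\Fix(B)\subset\Fix(D_c)$. Hence $\Fix(D_c)\supset d^\perp$, and equality holds by \eqref{e:notall} and Lemma \ref{l:curves}(c).

Finally, let $c$ and $c'$ be any adjacent curves. The observables $\Fix(\Gamma_c)$, $\Fix(D_c)$, and $\Fix(D_{c'})$ commute. Since $D_{c'}\subset\Gamma_c$, we have $X_c\in X_{c'}^\perp$ by Lemma \ref{l:fix}(a), and $X_c\ne X_{c'}$ by Lemma \ref{l:central}.
\end{proof}

\section{Proof of Theorem \ref{th2}}\label{s:proof}

A \emph{quantum homomorphism} from a graph $C$ to a countable graph $C'$ is a family of observables $X_c$, $c\in C$, with values in $C'$, such that for adjacent $c,c'$ the observables $X_c,X_{c'}$ commute and take adjacent values. Proposition \ref{p:X} provides one from $C(S_1)$ to $C(S_2)$. We write $\sim$ for adjacency.

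\subsection{Pentagons}
On a nonzero Hilbert space there is no quantum homomorphism from a $5$-cycle to a bipartite graph, because the side containing the value would have to alternate. The following computation is in the spirit of Schmidt's proof that the Petersen graph has no quantum symmetry \cite{Sc}.

\begin{lemma}\label{l:pentagon}
Let $X_1,\dots,X_5$ be a quantum homomorphism from a $5$-cycle to a graph without cycles of length $3$ or $4$. Then these five observables commute and take pairwise distinct values.
\end{lemma}

\begin{proof}
Let $P^i_x$ be the projections of $X_i$. Since there are no triangles,
\[
P^2_yP^4_y=\sum_{a,b}P^2_yP^1_aP^5_bP^4_y=0 .
\]
If $y\sim z\sim u$ and $u\ne y$, then $z$ is the only common neighbour of $y$ and $u$, so $P^2_yP^3_zP^4_u=P^2_yP^4_u$. As $X_3$ commutes with $X_2$, for $y\sim z$ we obtain
\[
P^2_yP^3_z=\sum_{u\sim z}P^2_yP^3_zP^4_uP^2_y=\sum_{u\sim z,\ u\ne y}P^2_yP^4_uP^2_y .
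\]
Let $x\ne x'$. As $X_1$ commutes with $X_2$, it follows that
\[
P^1_xP^2_yP^3_zP^1_{x'}=\sum_{u\sim z,\ u\ne y}\ \sum_vP^2_y\,P^1_xP^4_uP^5_vP^1_{x'}\,P^2_y .
\]
Consider a nonzero term. The vertex $y$ is adjacent to $x$ and $x'$. Since $X_5$ commutes with $X_1$ and $X_4$, the vertex $v$ is adjacent to $x$, $x'$, and $u$. There are no $4$-cycles, so $v=y$. But then $y,z,u$ is a triangle. Hence all terms vanish.

Summing over $y$, we get $P^1_xP^3_zP^1_{x'}=0$ for $x\ne x'$. So $X_1$ commutes with $X_3$, and by symmetry all five observables commute. Their values are distinct because a closed walk of length $5$ in a graph without triangles is a cycle.
\end{proof}

\subsection{The sphere with five punctures}
Let $\cC=C(S_{0,5})$. It is isomorphic to $C(S_{1,2})$ \cite{L}. Its vertices correspond to arcs joining two distinct punctures, and adjacent vertices correspond to disjoint arcs. It has no cycles of length $3$ or $4$, and any two embeddings of a $5$-cycle into $\cC$ differ by an element of $\Mod^\pm(S_{0,5})$; see \cite{L,AL}. Call two vertices \emph{linked} if they are distinct non-adjacent vertices of a $5$-cycle. Equivalently, the two arcs meet exactly in one common endpoint. Linked vertices have a unique common neighbour.

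\begin{lemma}\label{l:five}
{\rm(a)} The observables of a quantum homomorphism from $\cC$ to $\cC$ commute. For any edge $\{a,b\}$, they lie in the von Neumann algebra generated by those $X_c$ for which $c\sim a$ or $c\sim b$.

{\rm(b)} Every graph homomorphism $\cC\to\cC$ is an automorphism.
\end{lemma}

\begin{proof}
Place the punctures on the equator and label them cyclically by $\Z_5$. Let the \emph{side} $s_i$ be the equatorial arc from $i$ to $i+1$. Let the \emph{diagonals} $t_i^\pm$ be the arcs from $i-1$ to $i+1$ in the upper and lower hemispheres. Call a set of vertices \emph{saturated} if it contains the common neighbour of any two linked vertices in it (compare \cite{AL2}). Let $\Sigma$ be the smallest saturated set containing
\[
\Sigma_0=\{s_0,\dots,s_4,t_2^+\}.
\]

We claim that $\Sigma=\cC$. The vertex $t_{i+1}^\mp$ is the common neighbour of the linked vertices $t_i^\pm$ and $s_{i+3}$. So a saturated set which contains all sides and one diagonal contains all ten diagonals. Let $h$ be a positive or negative half-twist about a side. It maps each side to a side or a diagonal, and it maps some diagonal to a side. Hence the saturated set $h^{-1}\Sigma$ contains all sides and a diagonal, so $h\Sigma\subset\Sigma$. These half-twists generate $\Mod(S_{0,5})$, which is transitive on vertices. This proves the claim.

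(a) Any two vertices of $\Sigma_0$ are adjacent or linked, so their observables commute by Lemma \ref{l:pentagon}. By the same lemma, if $c,c'$ are linked and $c''$ is their common neighbour, then $X_c\ne X_{c'}$, and so $X_{c''}$ is a function of $X_c$ and $X_{c'}$. Thus, for any von Neumann algebra $\cA$, the set of vertices whose observables lie in $\cA$ is saturated. This gives the first assertion. For the second one, we may assume that $\{a,b\}=\{s_1,s_4\}$. Every vertex of $\Sigma_0$ other than $s_0$ is adjacent to $s_1$ or $s_4$, and $s_0$ is the common neighbour of the linked vertices $s_2$ and $s_3$.

(b) A homomorphism $\varphi$ is injective on $5$-cycles, so it preserves linked pairs. After composing with a mapping class, we may assume that it fixes all sides. The neighbours of $s_4$, with the relation of being linked, form a Farey graph. In it, the edge $\{s_1,s_2\}$ lies in exactly two triangles, with third vertices $t_2^\pm$. So, after composing with the reflection in the equator if necessary, $\varphi$ fixes $\Sigma_0$ pointwise. Its set of fixed vertices is saturated, hence $\varphi$ is the identity.
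\end{proof}

\subsection{Arbitrary surfaces}
Let $\xi(S_1)=\xi(S_2)=\xi\ge2$. The \emph{codimension} of a multicurve $\beta$ is $\xi-|\beta|$. Its link $\lk\beta$ is the join of the graphs $C(W)$ over its large pieces. In codimension two, the link is either isomorphic to $\cC$ or complete bipartite. A multicurve of codimension one contains a multicurve of codimension two with link $\cC$: remove one boundary curve of its large piece.

The next lemma is essentially known, by Shackleton \cite{Sh} for injective maps and by Hern\'andez Hern\'andez \cite{HH} and Irmak \cite{Ir} for edge-preserving maps. We include a proof which covers all pairs of surfaces.

\begin{lemma}\label{l:hom}
Every graph homomorphism $\varphi:C(S_1)\to C(S_2)$ is an isomorphism.
\end{lemma}

\begin{proof}
We show that $\varphi:\lk\beta\to\lk\varphi(\beta)$ is an isomorphism for every multicurve $\beta$; the lemma is the case $\beta=\varnothing$. If $\lk\beta\cong\cC$, the target is not bipartite, and Lemma \ref{l:five}(b) applies. Restricting to the neighbours of a vertex gives the case of codimension one. If $\beta$ has codimension two and a bipartite link, then $\varphi$ maps each side bijectively onto the set of neighbours of a vertex. So the target contains a $4$-cycle and is complete bipartite, and the map is an isomorphism.

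In codimension at least three we use induction and pass to the flag complexes. The map is an isomorphism on the link of each vertex, so it is a covering. The source is connected. The target is either the curve complex of a surface of complexity at least three, which is simply connected \cite{Ha}, or the join of a connected complex with a nonempty one, which is also simply connected. So the covering is an isomorphism.
\end{proof}

\begin{lemma}\label{l:classical}
The observables of any quantum homomorphism from $C(S_1)$ to $C(S_2)$ commute.
\end{lemma}

\begin{proof}
Let $\beta$ have codimension two and link $\cC$. The observables $X_c$, $c\in\lk\beta$, preserve each joint eigenspace of the observables of $\beta$. On such an eigenspace they form a quantum homomorphism to the link of a multicurve of codimension two on $S_2$. That link is not bipartite, so Lemma \ref{l:five}(a) applies on each eigenspace.

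For a pants decomposition $\Pi$ of $S_1$, let $N(\Pi)$ be the set of curves which intersect at most one curve of $\Pi$. Let $\cA_\Pi$ be the von Neumann algebra generated by their observables. Two intersecting curves of $N(\Pi)$ lie in $\lk\beta\cong\cC$ for some $\beta\subset\Pi$ of codimension two. So $\cA_\Pi$ is abelian. If a curve $c$ intersects exactly two curves $a,b\in\Pi$, then $\lk(\Pi\setminus\{a,b\})\cong\cC$, and $X_c$ lies in $\cA_\Pi$ by the second assertion of Lemma \ref{l:five}(a).

If $\Pi'$ differs from $\Pi$ in one curve, then every curve of $N(\Pi')$ intersects at most two curves of $\Pi$. Hence $\cA_{\Pi'}\subset\cA_\Pi$, and equality holds by symmetry. Any two pants decompositions are joined by such moves \cite{Hat}. So all the $X_c$ lie in one abelian algebra.
\end{proof}

\subsection{End of the proof}
By Lemma \ref{l:chain}, $\xi(S_1)=\xi(S_2)$. By Lemma \ref{l:classical}, the observables of Proposition \ref{p:X} have a joint spectral measure on the space of maps $C(S_1)\to C(S_2)$. It is carried by the graph homomorphisms, hence by $\cI$ (Lemma \ref{l:hom}). By the theorems of Ivanov, Korkmaz, and Luo \cite{I2,Ko,L}, the map $\Mod^\pm(S_i)\to\Aut(C(S_i))$ has finite kernel and an image of finite index. So $\cI$ is countable, and each of $\Gamma$ and $\Lambda$ acts on it freely with finitely many orbits.

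Let $H_\varphi$ be the spectral subspace of $\varphi\in\cI$. It is a $Q$-submodule, and $H=\bigoplus H_\varphi$. Conjugation by $(g,h)\in G_1\times G_2$ takes the projection of the event $X_c=d$ to that of $X_{gc}=hd$. Hence $(g,h)H_\varphi=H_{h\varphi g^{-1}}$. Consequently,
\[
\dim_{L(\Lambda)\ovt Q}H=\sum_{\varphi\in\Lambda\backslash\cI}\dim_QH_\varphi,\qquad
\dim_{L(\Gamma)\ovt Q}H=\sum_{\varphi\in\cI/\Gamma}\dim_QH_\varphi .
\]
The first formula shows that each $H_\varphi$ has finite $Q$-dimension. The second one then shows that $H$ has finite dimension over $L(\Gamma)\ovt Q$, and so over $L(G_1)\ovt Q$. Theorem \ref{th2} is proved. \qed

\section{The case of $\B'_n$}\label{s:braid}

Let $G=\Mod^\pm(S_{0,n+1})$, $n\ge3$, and let $G_\infty$ be the stabilizer of one puncture $\infty$. The orientation-preserving subgroup of $G_\infty$ is $\B_n/Z(\B_n)$. The center $Z(\B_n)$ is generated by a braid of exponent sum $n(n-1)$. So $\B'_n$ is a finite index subgroup of $G$, and $G_\infty/\B'_n\cong\mathbf D_{n(n-1)}$. Since $\infty$ is the only puncture fixed by $\B'_n$, the normalizer of $\B'_n$ in $G$ is $G_\infty$. By Dyer and Grossman \cite{DG}, $G_\infty\cong\Aut(\B_n)$, compatibly with the actions on $\B'_n$.

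For $n\ge4$ we have $G=\Aut(C(S_{0,n+1}))$ \cite{Ko,L}. An element which centralizes a finite index subgroup commutes with powers of all Dehn twists, so it is trivial. In particular, $M=L(\B'_n)$ is a $\mathrm{II}_1$ factor. By uniqueness of the trace on $M$, every $*$-homomorphism from $M$ to a tracial von Neumann algebra is normal.

\begin{proof}[Proof of Theorem \ref{th1}]
Apply Theorem \ref{th2} to $H=\ell^2(\B'_n)$ with $(g,h)v=\theta(u_g)vu_h^*$ and $Q=\C$. Here $\cI=G$, and the right dimension of $H$ is
\[
1=\sum_{\varphi\in\B'_n\backslash G}\dim H_\varphi .
\]
So exactly one coset $\B'_n\varphi$ contributes, and $\dim H_\varphi=1$. This coset is invariant under right multiplication by $\B'_n$. Hence $\varphi\B'_n\varphi^{-1}\subset\B'_n$, and equality holds because both groups have the same finite index. Thus $\varphi\in G_\infty$, and conjugation by $\varphi$ on $\B'_n$ is the restriction of some $\alpha\in\Aut(\B_n)$.

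The pairs $(g,\alpha(g))$ preserve the line $H_\varphi$. So a unit vector $w\in H_\varphi\subset L^2(M)$ satisfies $\theta(u_g)w=\chi(g)wu_{\alpha(g)}$ for a character $\chi$. Then $w^*w\in L^1(M)$ commutes with all $u_h$, so $w^*w=1$. Hence $w$ is a unitary of $M$.
\end{proof}

\begin{lemma}\label{l:fourier}
Let $n\ge4$ and $\alpha,\beta\in\Aut(\B'_n)$. Suppose that $u_{\beta(g)}=\chi(g)wu_{\alpha(g)}w^*$ for all $g$, where $\chi$ is a character and $w\in M$ is a unitary. Then $\chi=1$, and $\beta$ differs from $\alpha$ by an inner automorphism of $\B'_n$.
\end{lemma}

\begin{proof}
The absolute values of the Fourier coefficients of $w$ are square-summable and invariant under the maps $h\mapsto\beta(g)h\alpha(g)^{-1}$. So, for each $h$ in the support of $w$, the equality $\beta(g)=h\alpha(g)h^{-1}$ holds on a finite index subgroup. If $h$ and $h'$ both lie in the support, then $h^{-1}h'$ centralizes a finite index subgroup, whence $h=h'$. Thus $w$ is a multiple of some $u_h$, and the claim follows.
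\end{proof}

Theorem \ref{th1} and Lemma \ref{l:fourier} show that the restriction map $\Aut(\B_n)\to\Aut(\B'_n)$ is onto. It is injective because $\B'_n$ has trivial centralizer in $G$. This is the theorem of \cite{O1}.

\begin{proof}[Proof of Corollary \ref{cor1}]
By Theorem \ref{th1}, every unital endomorphism of $M$ is an automorphism, and the natural map $\Hom(\B'_n,\T)\rtimes G_\infty\to\Out(M)$ is onto. Its kernel is $\B'_n$ by Lemma \ref{l:fourier}. It remains to recall from \cite{GL} that the abelianization of $\B'_n$ is trivial for $n\ge5$ and is $\Z^2$ for $n=4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
(a) Write $M^t=pM_k(M)p$ and apply Theorem \ref{th2} to $H=p(\C^k\otimes\ell^2(\B'_n))$. Its right dimension is $t=\sum_{\B'_n\backslash G}\dim H_\varphi$, which is an integer. Its left dimension is $\sum_{G/\B'_n}\dim H_\varphi$. The function $\dim H_\varphi$ is constant on double cosets, and each double coset of a finite index subgroup contains equally many left and right cosets. So the left dimension is also $t$. The index is the product of the two dimensions.

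(b) For $n\le m$ the embeddings come from the inclusion $\B_n\subset\B_m$. For $n>m$ it suffices to exclude a nonzero $*$-homomorphism $\theta:M\to L(\B_m)$. Let $Q=L(Z(\B_m))$ and $H=\theta(1)\ell^2(\B_m)$. The subgroup $\B'_m\times Z(\B_m)$ has finite index in $\B_m$, so right multiplication makes $H$ a module of finite dimension over $L(\B'_m)\ovt Q$. Since $Q$ is central, uniqueness of the trace on $M$ gives $\tr(\theta(x)q)=\tr(x)\tr(\theta(1)q)$ for $x\in M$ and $q\in Q$. So the actions of $M$ and $Q$ extend to a normal representation of $M\ovt Q$. Thus $H$ is a $Q$-embedding of $\B'_n$ into $\B'_m$. This contradicts Theorem \ref{th2}, because $\xi(S_{0,n+1})=n-2>m-2\ge1$.
\end{proof}

\begin{remark}
Let $\xi(S)\ge2$ and $S\ne S_{1,2},S_{2,0}$, so that $\Mod^\pm(S)=\Aut(C(S))$. The proofs of Theorem \ref{th1} and Corollary \ref{cor2}(a) apply to every finite index subgroup $G_0\subset\Mod^\pm(S)$, with the normalizer of $G_0$ in place of $\Aut(\B_n)$. In particular, every unital endomorphism of $L(G_0)$ is an automorphism.
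\end{remark}

\begin{thebibliography}{99}

\bibitem{AR} C.~Anantharaman-Delaroche, J.~Renault, \emph{Amenable groupoids}, Monogr. Enseign. Math. 36, Geneva, 2000.

\bibitem{AL} J.~Aramayona, C.~J.~Leininger, \emph{Finite rigid sets in curve complexes}, J. Topol. Anal. 5 (2013), 183--203.

\bibitem{AL2} J.~Aramayona, C.~J.~Leininger, \emph{Exhausting curve complexes by finite rigid sets}, Pacific J. Math. 282 (2016), 257--283.

\bibitem{BIP} R.~Boutonnet, A.~Ioana, J.~Peterson, \emph{Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021), 445--482.

\bibitem{DHMS} R.~De Pool, P.~Huxford, D.~Minahan, J.~Schillewaert, \emph{Rigidity of maps between configuration spaces}, arXiv:2607.05826.

\bibitem{DV} D.~Drimbe, S.~Vaes, \emph{$W^*$-correlations of $\mathrm{II}_1$ factors and rigidity of tensor products and graph products}, arXiv:2507.04691.

\bibitem{DG} J.~L.~Dyer, E.~K.~Grossman, \emph{The automorphism groups of the braid groups}, Amer. J. Math. 103 (1981), 1151--1169.

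\bibitem{FM} B.~Farb, D.~Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem{GL} E.~A.~Gorin, V.~Ya.~Lin, \emph{Algebraic equations with continuous coefficients and some problems of the algebraic theory of braids}, Math. USSR-Sb. 7 (1969), 569--596.

\bibitem{Gu} A.~Gurieva, \emph{Self measurable embeddings of mapping class groups}, arXiv:2610.12054.

\bibitem{Ha} J.~L.~Harer, \emph{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. 84 (1986), 157--176.

\bibitem{Hat} A.~Hatcher, \emph{Pants decompositions of surfaces}, arXiv:math/9906084.

\bibitem{HH} J.~Hern\'andez Hern\'andez, \emph{Edge-preserving maps of curve graphs}, Topology Appl. 246 (2018), 83--105.

\bibitem{Ir} E.~Irmak, \emph{Edge preserving maps of the curve graphs in low genus}, Topology Proc. 54 (2019), 205--231.

\bibitem{I1} N.~V.~Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. 115, AMS, 1992.

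\bibitem{I2} N.~V.~Ivanov, \emph{Automorphisms of complexes of curves and of Teichm\"uller spaces}, Int. Math. Res. Not. 1997, no.~14, 651--666.

\bibitem{K1} Y.~Kida, \emph{The mapping class group from the viewpoint of measure equivalence theory}, Mem. Amer. Math. Soc. 196 (2008), no.~916; arXiv:math/0512230.

\bibitem{K2} Y.~Kida, \emph{Measure equivalence rigidity of the mapping class group}, Ann. of Math. 171 (2010), 1851--1901.

\bibitem{Kl} E.~Klarreich, \emph{The boundary at infinity of the curve complex and the relative Teichm\"uller space}, arXiv:1803.10339.

\bibitem{KM} K.~Kordek, D.~Margalit, \emph{Homomorphisms of commutator subgroups of braid groups}, arXiv:1910.06941.

\bibitem{Ko} M.~Korkmaz, \emph{Automorphisms of complexes of curves on punctured spheres and on punctured tori}, Topology Appl. 95 (1999), 85--111.

\bibitem{L} F.~Luo, \emph{Automorphisms of the complex of curves}, Topology 39 (2000), 283--298.

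\bibitem{O1} S.~Yu.~Orevkov, \emph{Automorphism group of the commutator subgroup of the braid group}, arXiv:1506.05517.

\bibitem{O2} S.~Yu.~Orevkov, \emph{Homomorphisms of commutator subgroups of braid groups with small number of strings}, arXiv:2010.02446.

\bibitem{Oz} N.~Ozawa, \emph{Solid von Neumann algebras}, Acta Math. 192 (2004), 111--117.

\bibitem{P} S.~Popa, \emph{Strong rigidity of $\mathrm{II}_1$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. 165 (2006), 369--408.

\bibitem{PV} S.~Popa, S.~Vaes, \emph{$W^*$-rigidity paradigms for embeddings of $\mathrm{II}_1$ factors}, arXiv:2102.01664.

\bibitem{Sc} S.~Schmidt, \emph{The Petersen graph has no quantum symmetry}, Bull. Lond. Math. Soc. 50 (2018), 395--400.

\bibitem{Sh} K.~J.~Shackleton, \emph{Combinatorial rigidity in curve complexes and mapping class groups}, Pacific J. Math. 230 (2007), 217--232.

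\bibitem{W} \emph{$W^*$-superrigidity of mapping class groups of closed surfaces and central quotients of braid groups}, preprint, arXiv:2612.44444.

\end{thebibliography}
\end{document}
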